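# The small-mass law of Burgers turbulence in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inviscid Burgers equation in $\mathbb R^d$ with an isotropic, curl-free Gaussian initial velocity of scaling index $H\in(-1,1)$. We prove that all mass is concentrated in points, and that the fraction carried by points of mass at most $m$ is asymptotic to a constant times $m^{1-H}(\log 1/m)^{d-1}$ as $m\to0$. This proves the exponent conjectured by She–Aurell–Frisch and by Vergassola–Dubrulle–Frisch–Noullez, and shows that the pure power law needs a logarithmic correction when $d\ge2$. For $0<H<1$ we also prove that the regular Lagrangian points have Hausdorff dimension $dH$.

## 1. Introduction

### The model

Fix $d\ge1$ and $-1<H<1$. Let $\psi$ be a continuous centred Gaussian field on $\mathbb R^d$ such that
$$\operatorname{Var}\nu(\psi)=c_0\int|\hat\nu(k)|^2|k|^{-d-2-2H}\,dk\tag{1.1}$$
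for every finitely supported signed measure $\nu$ that annihilates affine functions. Consider the vanishing-viscosity solution of
$$\partial_tu+(u\cdot\nabla)u=0,\qquad u(\cdot,0)=\nabla\psi .$$
For $d=1$, the initial velocity is fractional Brownian motion if $0<H<1$, and white noise if $H=-1/2$. By self-similarity it suffices to consider time $1$. Put
$$\Phi(q)=\tfrac12|q|^2+\psi(q),\qquad \Gamma(x)=\operatorname*{argmin}_q\,(\Phi(q)-x\cdot q).$$
The Hopf–Lax formula gives $u(x,1)=x-q$ whenever $\Gamma(x)=\{q\}$. The set of *regular Lagrangian points* is $S=\bigcup_x\Gamma(x)$, the set where $\Phi$ touches its convex envelope.

As in the adhesion model of cosmology [14, 15], the mass distribution is the image of Lebesgue measure under the gradient of the convex envelope. Its atom at $x$ is the volume of $\operatorname{conv}\Gamma(x)$. We call $\operatorname{conv}\Gamma(x)$ a *cell* if this volume is positive. For $d=1$ the cells are the shock intervals. The cells and $S$ do not change when an affine function is added to $\psi$, so their laws are translation invariant.

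Let $M$ be the volume of the cell containing the origin, with $M=0$ if there is none. The *mass function*, the mean number of cells of a given mass per unit volume, is
$$\mathsf n(dm)=m^{-1}\,\mathbb P(M\in dm).$$

### Previous results

Simulations and scaling arguments of She, Aurell and Frisch [12] and of Vergassola, Dubrulle, Frisch and Noullez [15] led to the conjecture that, in every dimension,
$$\mathsf n(dm)\propto m^{-1-H}\,dm\qquad(m\to0).\tag{1.2}$$
See [14] for later simulations. To my knowledge, (1.2) has been established only in the two one-dimensional Markov cases: Brownian velocity (Sinai [13], Bertoin [2]) and white-noise velocity (Groeneboom [5], Avellaneda–E [1], Frachebourg–Martin [4]).

For $d=1$ and $0<H<1$, Handa [6] proved $\dim S\ge H$. Molchan [8], building on [9], proved the Sinai–Frisch conjecture $\dim S=H$, through a persistence estimate with an error factor $e^{C\sqrt{\log T}}$. Large shocks were studied in [7]. Recently Mönch [10] constructed the local limit of fractional Brownian motion of index less than $1/2$ at its maximum. That process is our $\psi$ for $d=1$ and $H<-1/2$, and his proof uses total positivity. I know of no rigorous result on (1.2) or on $\dim S$ for $d\ge2$.

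### New results

**Theorem A.** Let $d\ge1$ and $-1<H<1$. Then $M>0$ almost surely, so the mass distribution is purely atomic. There is $A\in(0,\infty)$ such that
$$\mathbb P(M\le m)\sim\frac{A}{1-H}\,m^{1-H}\Big(\log\frac1m\Big)^{d-1}\qquad(m\to0).$$
In particular, if $H>0$, then $\mathsf n((m,\infty))\sim (A/H)\,m^{-H}(\log 1/m)^{d-1}$.

The constant is
$$A=\frac{(d!)^{-H}}{(d-1)!}\prod_{j=1}^d\frac{\kappa\beta_j}{2},\qquad \beta_j=\int_{S^{d-1}}(\theta_1^2+\dots+\theta_j^2)^{(1+H)/2}\,d\theta,\tag{1.3}$$
where $d\theta$ is surface measure. The number $\kappa$ is identified as a limit in Proposition 7; we have no closed formula for it.

**Theorem B.** Let $d\ge1$ and $0<H<1$. There are constants $c,C>0$ such that
$$c\,r^{d(1-H)}\le\mathbb P\big(S\cap\{|q|\le r\}\ne\emptyset\big)\le C\,r^{d(1-H)}\qquad(0<r\le1).$$
Almost surely $\dim S=dH$, and $S$ has locally finite $dH$-dimensional Hausdorff measure.

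### Method

We view $\Phi$ from a point where it touches a supporting hyperplane. The resulting law is log-concave, and its mean is a positive kernel applied to the intensity of second contacts. These two facts determine the order of that intensity at every small scale (§3). Gaussian integration by parts extends the upper bound to any number of contacts (§4). A contraction inequality shows that the intensity near one contact forgets the others (§5).

Cells turn out to be simplices. Those with edge scales $r_1\ge\dots\ge r_d$ have density of order $(r_1\cdots r_d)^{-H}$, and the logarithm counts the ways of writing $m\approx r_1\cdots r_d$ (§6). A logarithm arises in the same way for the separable potentials considered in [14], where masses are products of one-dimensional masses.

We use the Cameron–Martin formula, standard chaining, and Prékopa's theorem [11] that marginals of log-concave functions are log-concave.

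Throughout, $\alpha=1+H\in(0,2)$, $B_r$ is the open ball of radius $r$ about $0$, and
$$\Delta_zf=f(z)+f(-z)-2f(0).$$
Constants never depend on the lattice mesh or on the scales.

## 2. Contact weights

### 2.1 White noise

Let $\xi$ be white noise on $\mathbb H=\mathbb R^d\times(0,\infty)$ with control measure $d\lambda=t^{-d-1}dx\,dt$. Fix a nonzero radial $\phi\ge0$ in $C_c^\infty(B_1)$, and put $\phi_{x,t}(q)=t^\alpha\phi((q-x)/t)$. For $E\subset\mathbb H$ let
$$\psi_E(q)=\int_E\Big[\phi_{x,t}(q)-1_{t>1}\big(\phi_{x,t}(0)+q\cdot\nabla\phi_{x,t}(0)\big)\Big]\,\xi(dx\,dt).$$
By Plancherel's theorem, $\psi_{\mathbb H}$ satisfies (1.1) after $\phi$ is normalized. We may therefore take $\psi=\psi_{\mathbb H}$.

This field is isotropic. Translating or dilating the noise replaces it by $\psi(y+\cdot)$ or $r^{-\alpha}\psi(r\,\cdot)$, up to an affine function. Its finite-dimensional laws are nondegenerate, because small $t$ contribute independently at distinct points. We use the standard facts that almost surely $\psi(q)=o(|q|^2)$ at infinity and that, for $H>0$, $\nabla\psi$ is locally Hölder of every order less than $H$.

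For $a\in L^2(\lambda)$ let $Ra(q)=\operatorname{Cov}(\xi(a),\psi(q))$, understood modulo affine functions. If $a$ is bounded with compact support, we use the compactly supported representative $Ra=\int a\,\phi_{x,t}\,d\lambda$. Define
$$[a]=\|a\|_2+\int_0^\infty\sup_x|a(x,t)|\,\frac{dt}t .$$
We write $Q[F]=\int F\,dQ$, and call a finite measure $Q$ on the noise *$K$-tame* if
$$Q[e^{\xi(a)}]\le Ke^{K[a]^2}\quad\text{for all }a.$$
Tameness is preserved by translations and dilations of the noise.

Put $U=\{(x,t):|x|+t<1\}$ and
$$\|g\|=\|g\|_{C(\bar B_1)}+\|g\|_{C^2(\bar B_{1/4})},\qquad \|g\|_+=\|g\|_{C^{\alpha/4}(\bar B_1)}+\|g\|_{C^3(\bar B_{1/4})},$$
$$\operatorname{osc}_r=r^{-\alpha}\inf_{\ell\text{ affine}}\ \sup_{B_{2r}}|\psi-\ell|.$$

**Lemma 1.** If $Q$ is $K$-tame and $X$ is one of $\sup_{B_2}|\psi|$, $\|\psi_{U^c}\|_+$ or $\operatorname{osc}_r$, then $Q(X>u)\le C_Ke^{-c_Ku^2}$.

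*Proof.* Tameness gives $Q(|\xi(a)|>u[a])\le2Ke^{-u^2/(4K)}$. For $q,q'\in B_2$, the kernel $a$ of $\psi_E(q)-\psi_E(q')$ is bounded by $C|q-q'|^{\alpha/2}\min(t^{\alpha/2},t^{\alpha-2})$. For each $t$ it is supported on a set of volume at most $Ct^d$. Hence $[a]\le C|q-q'|^{\alpha/2}$. The kernel of $\psi_E(0)$ has $[a]\le C$. Chaining bounds the supremum and Hölder norms.

On $B_{1/2}$ only $t\ge1/4$ contribute to $\psi_{U^c}$, so the same argument applies there to its derivatives. The claim for $\operatorname{osc}_r$ follows by dilation. ∎

### 2.2 Definition and identities

Let $\Lambda=\varepsilon\mathbb Z^d$ with $\varepsilon\le1/(4\sqrt d)$. Write $\Phi=h+\psi$, where $h=|q|^2/2$ unless stated otherwise. Give affine functions $\ell(q)=c+p\cdot q$ the measure $d\ell=dc\,dp$, and put $W=\Phi-\ell$. For a finite nonempty $Y\subset\Lambda$ define
$$Z_Y[F]=\int d\ell\ \mathbb E\Big[F\prod_{y\in Y}\delta(W(y))\ 1\{W\ge0\text{ on }\Lambda\setminus Y\}\Big].$$
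The delta functions mean Gaussian conditioning on $W|_Y=0$, multiplied by the density of $W|_Y$ at $0$. Put
$$Z_Y=Z_Y[1],\qquad \mu_Y(z)=Z_{Y\cup z}/Z_Y\quad(z\in\Lambda\setminus Y),$$
with $0/0=0$. We regard $\mu_Y$ as a measure, the intensity of one more contact.

To compute with these weights, first replace $\Lambda$ by a finite box containing $Y$ in its interior. Under $\mathbb P\otimes d\ell$, the values of $W$ in the box have density $\varrho(w)=Ce^{-\mathcal E(w-h)}$. Here $\mathcal E\ge0$ is a quadratic form whose kernel consists of the affine functions. It is coercive on the cone $\{w\ge0,\ w|_Y=0\}$, so all the integrals below are finite. The Cameron–Martin formula gives
$$Z_Y[e^{\xi(a)}]=e^{\|a\|_2^2/2}\int_{w\ge0,\ w|_Y=0}\varrho(w-Ra)\,dw.\tag{2.1}$$

Suppose a representative of $Rb$ vanishes on $Y$. Replace $a$ by $a+sb$ and translate $w$ by $sRb$, so that the domain becomes $\{w\ge-sRb,\ w|_Y=0\}$. Differentiating at $s=0$ gives
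$$\sum_{z\notin Y}Rb(z)\,Z_{Y\cup z}[e^{\xi(a)}]=Z_Y\big[(\xi(b)-\langle a,b\rangle)\,e^{\xi(a)}\big].\tag{2.2}$$
As the box grows, the measures $Z_Y[\cdot]$ decrease to those on $\Lambda$. Thus (2.2) holds on $\Lambda$ when $Rb$ has compact support.

A translate of $|q|^2/2$ differs from it by an affine function. So the weights on $\Lambda$ are invariant under simultaneous translation of $Y$ and the noise.

Let $q_\varepsilon(p)$ minimize $\Phi(q)-p\cdot q$ on $\Lambda$, and let $V_y$ be the volume of $\{p:q_\varepsilon(p)=y\}$. For a function $F$ of the noise,
$$Z_{\{y\}}[F]=\mathbb E[FV_y],\qquad Z_{\{y\}}=\varepsilon^d.\tag{2.3}$$
The first identity follows by integrating over $c$. For the second, $q_\varepsilon(p)=p+o(|p|)$ implies $|B_T|^{-1}\sum_{y\in B_T}V_y\to1$ almost surely. The $V_y$ are identically distributed and integrable, so these averages are uniformly integrable and we may take expectations. This is a $d$-dimensional form of Molchan's telescoping identity [8].

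For $Y=\{y_0,\dots,y_n\}$, let $D(Y)$ be the $n$-volume of the parallelotope spanned by the $y_i-y_0$, with $D=1$ if $n=0$. The convex envelope of $\Phi|_\Lambda$ almost surely induces a triangulation of $\mathbb R^d$. If $|Y|=d+1$, the change of variables $\ell\mapsto\ell|_Y$ gives
$$\mathbb P(Y\text{ spans a simplex of the triangulation})=D(Y)Z_Y.\tag{2.4}$$

## 3. One contact

In this section we allow $h(q)=|q|^2/2+\tau|q|$ with $\tau\ge0$. Positive $\tau$ is needed only in §7. Write $\mathbf P=Z_{\{0\}}[\cdot]/Z_{\{0\}}$, with expectation $\mathbf E$, and $\mu=\mu_{\{0\}}$.

**Proposition 2.** The following hold, with constants independent of $\varepsilon$ and $\tau$.

(a) $\mu(r\le|z|\le2r)\le Cr^{-\alpha}$ for all $r>0$.

(b) $\mathbf P$ is $C$-tame.

(c) If $\tau=0$, there are $\Theta,c>0$ such that $\mu(r/\Theta\le|z|\le\Theta r)\ge cr^{-\alpha}$ for $\varepsilon\le r\le c$.

(d) If $H>0$, then $Z_{\{0\}}\le\varepsilon^d\exp(C\tau\varepsilon^{-H})$.

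*Proof.* We work in a large finite box centred at $0$; the estimates then pass to the limit. By reflection symmetry $\mu$ is even, so (2.2) gives
$$\mathbf E\,\xi(a)=\tfrac12\sum_z\mu(z)\,\Delta_z(Ra).\tag{3.1}$$
By (2.1) and Prékopa's theorem, $s\mapsto e^{-s^2\|a\|_2^2/2}\,\mathbf Ee^{s\xi(a)}$ is log-concave. This gives a bound of Brascamp–Lieb type [3]:
$$\mathbf E\,e^{\xi(a)-\mathbf E\xi(a)}\le e^{\|a\|_2^2/2}.\tag{3.2}$$

The kernel
$$\mathcal K(q,z)=\operatorname{Cov}(\Delta_q\psi,\Delta_z\psi)=4c_0\int(1-\cos k\cdot q)(1-\cos k\cdot z)\,|k|^{-d-2\alpha}\,dk$$
is continuous, homogeneous of degree $2\alpha$, and strictly positive for $q,z\ne0$. The mean $\bar w=\mathbf EW$ is even and vanishes at $0$. Hence (3.1) gives
$$\bar w(q)=h(q)+\tfrac14\sum_z\mathcal K(q,z)\mu(z).\tag{3.3}$$

(a) Let $\mathcal A$ be the set of points of the box with $r\le|z|\le2r$, and put $x=r^\alpha\mu(\mathcal A)$. The function $s\mapsto\mathbf P(W\ge s\text{ on }\mathcal A)$ is log-concave on $[0,\infty)$. At $0$ it has value $1$ and right derivative $-\mu(\mathcal A)$. Therefore
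$$\mathbf P(W\ge r^\alpha\text{ on }\mathcal A)\le e^{-x}.\tag{3.4}$$
On the other hand, (3.3) gives $\bar w\ge c_1xr^\alpha$ on $\mathcal A$. We show that these two facts are incompatible for large $x$.

Define $X_i=(W(re_i)-W(-re_i))/(2r)$, and write
$$W(q)=\bar w(q)+X\cdot q+F(q).$$
Then $F$ is the $\mathbf P$-centred version of
$$\psi(q)-\psi(0)-\sum_iq_i\,\frac{\psi(re_i)-\psi(-re_i)}{2r}.$$
By (3.2), scaling and chaining, there is a constant $B$ such that $\sup_{\bar B_{2r}}|F|\le Br^\alpha$ outside an event of probability at most $2^{-d-2}$. Since $W\ge0$ on $\mathcal A$, the deterministic set
$$\mathcal D=\{v:\ \bar w(q)+v\cdot q\ge-Br^\alpha\text{ for all }q\in\mathcal A\}$$
satisfies $\mathbf P(X\in\mathcal D)\ge1/2$.

The vector $X$ has an even log-concave density, which is therefore nonincreasing along rays. So $\mathbf P(X\in\mathcal D/2)\ge2^{-d-1}$. It follows that, with probability at least $2^{-d-2}$,
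$$W\ge\tfrac12\bar w-\tfrac32Br^\alpha\ge\tfrac12(c_1x-3B)\,r^\alpha\quad\text{on }\mathcal A.$$
Thus either $c_1x\le3B+2$, or (3.4) gives $x\le(d+2)\log2$.

(b) We have $\int|\Delta_z\phi_{x,t}|\,dx\le Ct^{\alpha+d}\min(1,|z|^2/t^2)$. By (a) and $0<\alpha<2$,
$$\sum_z\mu(z)\min(1,|z|^2/t^2)\le Ct^{-\alpha}.$$
So (3.1) gives $|\mathbf E\xi(a)|\le C[a]$. Now apply (3.2).

(c) Choose $q\in\Lambda$ with $r/2\le|q|\le r$, and let $\zeta=\Delta_q\psi$. By reflection symmetry, $\operatorname{Cov}(\zeta,\psi(\cdot))$ equals $\frac12\mathcal K(q,\cdot)$ modulo an affine function. This function is nonnegative and vanishes at $0$. Hence $V_0$ is nondecreasing in $\zeta$ when the part of $\psi$ independent of $\zeta$ is fixed.

Since $\mathbf P$ has density proportional to $V_0$, we get $\mathbf E\zeta_+\ge\mathbb E\zeta_+=c|q|^\alpha$. Also $\zeta\ge-|q|^2$ under $\mathbf P$. For small $r$, (3.1) therefore gives
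$$\sum_z\mathcal K(q,z)\mu(z)\ge cr^\alpha.$$

Let $\delta=\frac12\min(\alpha,2-\alpha)$. From $1-\cos s\le2|s|^{\alpha+\delta}$ we obtain $\mathcal K(q,z)\le C|q|^{\alpha\pm\delta}|z|^{\alpha\mp\delta}$ for both choices of sign. By (a), the terms with $|z|\notin[r/\Theta,\Theta r]$ contribute at most $C\Theta^{-\delta}r^\alpha$. Take $\Theta$ large, and use $\mathcal K\le C_\Theta r^{2\alpha}$ on the remaining terms.

(d) Differentiating as in (2.2) and using (a) gives $\partial_\tau\log Z_{\{0\}}=\sum_z|z|\mu(z)\le C\varepsilon^{-H}$. Integrate in $\tau$, let the box grow, and use (2.3). ∎

## 4. Several contacts

For $|Y|=n+1$ and $1\le k\le n$, let $s_k(Y)$ be the maximum, over all $(k+1)$-point subsets of $Y$, of the smallest distance within the subset. Then $s_1\ge\dots\ge s_n$, where $s_1$ is the diameter and $s_n$ is the smallest distance in $Y$.

If $\{y,z\}$ is a closest pair and $Y'=Y\setminus z$, then
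$$s_k(Y')\le s_k(Y)\le2s_k(Y')\qquad(k<n).\tag{4.1}$$
Indeed, $s_n(Y)\le s_k(Y')$, which settles the case where an optimal subset contains both $y$ and $z$. Otherwise, replacing $z$ by $y$ loses at most $s_n(Y)$. Also $D(Y)\le s_n(Y)D(Y')$, so by induction $D(Y)\le\prod_ks_k(Y)$.

For a nonincreasing sequence $\mathbf r=(r_1,\dots,r_n)$ of integer powers of $2$, define the class
$$\mathcal C(\mathbf r)=\{Y\subset\Lambda:\ 0\in Y,\ |Y|=n+1,\ r_k\le s_k(Y)<2r_k\text{ for all }k\}.$$
Put
$$v(\mathbf r)=r_1\cdots r_n,\qquad Q_{\mathbf r}=v(\mathbf r)^\alpha\,\varepsilon^{-d}\sum_{Y\in\mathcal C(\mathbf r)}Z_Y[\cdot].$$
For $n=0$ we have $v=1$ and $Q_{\mathbf r}=\mathbf P$. We set $s_0=r_0=\infty$.

**Proposition 3.** The measure $Q_{\mathbf r}$ is $K_n$-tame, uniformly in $\mathbf r$ and $\varepsilon$. For $n\ge1$,
$$Q_{\mathbf r}[1]\le C_n\min(1,1/r_1).\tag{4.2}$$

*Proof.* We use induction on $n$, starting from Proposition 2(b). Put $r=r_n$ and fix a finite $1/10$-net $\{x_i\}$ of $B_2$. For $y\in\Lambda$, let $b_{y,i}$ be the indicator of
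$$\{|x-y-rx_i|<r/5,\quad r/20<t<r/10\}.$$
Then $[b_{y,i}]\le C$. The function $Rb_{y,i}$ is nonnegative, equals $cr^\alpha$ within distance $r/10$ of $y+rx_i$, and vanishes beyond distance $3r/10$.

Given $Y\in\mathcal C(\mathbf r)$, choose a closest pair $\{y,z\}$ with $z\ne0$. By (4.1), $Y'=Y\setminus z$ lies in a class $\mathcal C(\mathbf r')$ with $r'_k\in\{r_k/2,r_k\}$ for $k<n$. For some $i$ we have $Rb_{y,i}(z)=cr^\alpha$ and $Rb_{y,i}=0$ on $Y'$.

For any $b=b_{y,i}$ with $Rb=0$ on $Y'$, identity (2.2) and the inequality $s\le e^s$ give
$$\sum_zRb(z)Z_{Y'\cup z}[e^{\xi(a)}]\le e^{C[a]}\,Z_{Y'}\big[e^{2\xi(a)}+e^{2\xi(b)}\big].$$
Consequently,
$$\sum_{Y\in\mathcal C(\mathbf r)}Z_Y[e^{\xi(a)}]\le Cr^{-\alpha}e^{C[a]}\sum_{\mathbf r',\,i}\ \sum_{Y'\in\mathcal C(\mathbf r')}\ \sum_{y\in Y'}Z_{Y'}\big[e^{2\xi(a)}+e^{2\xi(b_{y,i})}\big].$$
The induction hypothesis bounds the first term. For the second, the bijection $(Y',y)\mapsto(Y'-y,-y)$ and translation invariance give
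$$\sum_{Y'}\sum_{y\in Y'}Z_{Y'}[e^{2\xi(b_{y,i})}]=n\sum_{Y'}Z_{Y'}[e^{2\xi(b_{0,i})}].$$
The induction hypothesis applies again, and tameness follows.

Now let $r_1\ge1$ and $Y\in\mathcal C(\mathbf r)$. Some $y\in Y$ has $r_1/2\le|y|<2r_1$. Write $y=y'+y''$ with $y',y''\in\Lambda$ and $|y'-y''|\le1/4$. Under $Z_Y$,
$$0\le W(y')+W(y'')-W(0)-W(y)\le-y'\cdot y''+4r_1^\alpha\operatorname{osc}_{r_1}.$$
Thus $\operatorname{osc}_{r_1}\ge cr_1^{2-\alpha}$, and Lemma 1 gives (4.2). ∎

If $Y\in\mathcal C(\mathbf r)$ and $0<|z|<r_n/3$, then $\{0,z\}$ is the unique closest pair of $Y\cup z$. So (4.1) and Proposition 3 for $n+1$ give, for every $r>0$,
$$v(\mathbf r)^\alpha\varepsilon^{-d}\sum_{Y\in\mathcal C(\mathbf r)}Z_Y\,\mu_Y\big(r\le|z|<2r,\ |z|<r_n/3\big)\le Cr^{-\alpha}.\tag{4.3}$$

For a translation-invariant function $\varphi$ of $Y$, put
$$\langle\varphi\rangle_n^\varepsilon=\frac{\varepsilon^{-d}}{n+1}\sum_{Y\ni0,\ |Y|=n+1}Z_Y\,\varphi(Y).$$
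This counts each translation class once. Let $M_\varepsilon$ be the volume of the lattice simplex containing an independent uniform point of $[0,\varepsilon]^d$. By (2.4), for bounded $\gamma$,
$$\mathbb E\,\gamma(M_\varepsilon)=\frac1{d!}\big\langle D^2\,\gamma(D/d!)\big\rangle^\varepsilon_d.\tag{4.4}$$

**Lemma 4.** $M_\varepsilon\to M$ in law as $\varepsilon\to0$.

*Proof.* We first show that almost surely every $\Gamma(x)$ spanning a cell has exactly $d+1$ points. Otherwise there are disjoint closed rational balls $E_0,\dots,E_{d+1}$, with no hyperplane meeting all of $E_0,\dots,E_d$, and an affine $\ell$ such that $\min_{E_i}(\Phi-\ell)=0$ for every $i$.

Fix the balls. The conditions for $i\le d$ determine $\ell$, because the difference of two solutions has a zero in each of these balls. Choose $b$ with $Rb=1$ on $E_{d+1}$ and $Rb=0$ on the other balls. On every line $\Phi+sRb$, the event holds for at most one $s$. It therefore has probability zero.

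By stationarity, the origin is almost surely not on the boundary of a cell. Take any sequence $\varepsilon\to0$, and let $\ell_\varepsilon$ be the affine function of the simplex defining $M_\varepsilon$. It is bounded above on $B_1$, and bounded below at a point tending to $0$. So $\ell_\varepsilon$ stays bounded, and so do the vertices, by the growth of $\Phi$.

Any subsequential limit $\ell$ satisfies $\ell\le\Phi$. The limiting vertices lie in $\Gamma(\nabla\ell)$, and their convex hull contains $0$. If $M=0$, this hull must be degenerate. If $0$ is interior to a cell, then $\ell$ is the affine function of that cell, and the limiting vertices are exactly its $d+1$ vertices. In both cases $M_\varepsilon\to M$. ∎

For sequences of length $d$ and every $v>0$,
$$\sum_{\mathbf r:\ v(\mathbf r)=v}\min(1,1/r_1)\le C\big(1+\log_+(1/v)\big)^{d-1}.\tag{4.5}$$
Indeed, if $r_1\le T$, then every $r_k$ lies in $[vT^{1-d},T]$. There are thus at most $C(1+\log_+(T^d/v))^{d-1}$ such sequences. Multiply by $1/T$ and sum over $T=1,2,4,\dots$.

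By (4.2) and (4.4),
$$\mathbb P(M_\varepsilon\le m)\le C\sum_{\mathbf r}v(\mathbf r)^{-\alpha}\min(v(\mathbf r),m)^2\min(1,1/r_1).$$
Using (4.5), $0<\alpha<2$ and Lemma 4, we obtain
$$\mathbb P(M\le m)\le Cm^{2-\alpha}(\log1/m)^{d-1}\qquad(m\le1/4).\tag{4.6}$$
In particular $M>0$ almost surely. By stationarity and Fubini's theorem the cells cover almost all of $\mathbb R^d$, so the mass distribution is purely atomic.

## 5. The contact intensity at small scales

For $f\in C_c(\mathbb R^d\setminus0)$ put
$$f_r(z)=r^\alpha f(z/r),\qquad I(f)=\int f(z)|z|^{-d-\alpha}\,dz.$$
Call $f$ a *test function* if $f=Ra$ with $a\in C_c^\infty(\{|x|>t>0\})$. Then $f_r=Ra^r$, where $a^r(x,t)=a(x/r,t/r)$ has the same $L^2$ norm as $a$. By mollification, every $f\in C_c(\mathbb R^d\setminus0)$ is a uniform limit of test functions supported in any given neighbourhood of its support.

### 5.1 The continuum limit for one contact

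Write $\mu^\varepsilon$ for $\mu_{\{0\}}$ on $\varepsilon\mathbb Z^d$. Let $f=Ra$ be a test function, and let $\zeta(y)=\xi(a(\cdot-y,\cdot))$, a smooth stationary field. Take a radial $\chi\in C_c(B_1)$ with integral $1$. By (2.2), (2.3) and translation invariance,
$$\mu^\varepsilon(f)\,\varepsilon^d\sum_{y\in\Lambda}\chi(y)=\mathbb E\int(\chi\zeta)(q_\varepsilon(p))\,dp.$$
For almost every $p$ the set $\Gamma(p)$ is a single point, and $q_\varepsilon(p)$ converges to it. The integrand vanishes unless $|p|\le C\sup_{B_2}|\Phi|$. By dominated convergence the right side converges, and its limit is unchanged by orthogonal transformations of $f$.

Together with Proposition 2(a), this shows that $\mu^\varepsilon$ converges vaguely on $\mathbb R^d\setminus0$ to an $O(d)$-invariant measure $\bar\mu$.

### 5.2 Dependence on the surroundings

The field $\psi_U$ vanishes outside $B_1$. Its covariance matrix $\mathsf K$ on $\Lambda\cap B_1$ is nondegenerate. For a function $g$ on $\bar B_1$ define
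$$\mathcal Z(g)=\mathbb E\big[\delta(g(0)+\psi_U(0))\,1\{g+\psi_U\ge0\text{ on }(\Lambda\cap B_1)\setminus0\}\big],\qquad \nu^g(z)=\frac{\partial\log\mathcal Z}{\partial g(z)}.$$
Then $\nu^g$ is a signed measure on $\Lambda\cap B_1$, nonnegative away from $0$. Put
$$\|\nu\|_*^2=\operatorname{Var}\nu(\psi_U)=\int_U\nu(\phi_{x,t})^2\,d\lambda,\qquad N(g)=1+\|g\|_+^2+\sum_z|z|^2\nu^g(z).$$

**Lemma 5.** Uniformly in $\varepsilon$,
$$\|\nu^g-\nu^{g'}\|_*^2\le C\,\|g-g'\|\,\big(N(g)+N(g')\big).$$

*Proof.* The function $-\log\mathcal Z$ is convex by Prékopa's theorem. Its Hessian is $\mathsf K^{-1}$ minus a covariance matrix. So $\nu:=\nu^g-\nu^{g'}$ equals $-\mathsf A(g-g')$ for a symmetric matrix $\mathsf A$ with $0\le\mathsf A\le\mathsf K^{-1}$. Since $\mathsf{AKA}\le\mathsf A$, we obtain the co-coercivity inequality of convex analysis,
$$\|\nu\|_*^2\le-\nu(g-g').$$

Let $\delta=\|g-g'\|$, and let $\ell$ be the first-order Taylor polynomial of $g-g'$ at $0$. Take $b(x,t)=c\,\ell(x)\,1\{|x|<1/2,\ 1/8<t<1/4\}$. Because $\phi$ is radial, a fixed choice of $c$ gives $Rb=\ell$ on $B_{1/4}$. Hence
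$$|(g-g'-Rb)(z)|\le C\delta|z|^2\quad\text{on }B_1.$$
Since $b$ is supported in $U$, also $|\nu(Rb)|\le C\delta\|\nu\|_*$. Therefore
$$\|\nu\|_*^2\le C\delta\|\nu\|_*+C\delta\big(N(g)+N(g')\big).$$
The lemma follows because $\delta\le C(N(g)+N(g'))^{1/2}$. ∎

**Lemma 6.** Given a test function $f=Ra$ and $K,\eta>0$, there is $J$ with the following property, for every $\varepsilon$. Let $\pi_0,\dots,\pi_J$ be measures on functions $g$ with $\pi_j[N]\le K$, where $\pi_0$ is a probability measure. Put $\bar\nu=\pi_0[\nu^g]$. If $a^{\sigma_1},\dots,a^{\sigma_J}$ have disjoint supports contained in $U$, then
$$\frac1J\sum_{j=1}^J\pi_j\big[\,|(\nu^g-\bar\nu)(f_{\sigma_j})|\,\big]\le\eta.$$

*Proof.* Here constants may depend on $a$ and $K$. Bessel's inequality gives
$$\sum_j\nu(f_{\sigma_j})^2\le\|a\|_2^2\,\|\nu\|_*^2\quad\text{for every }\nu.$$
By Lemma 5, $\|\nu^g-\bar\nu\|_*\le CN(g)^{3/4}$. So the set $\{N>T\}$ contributes at most $CT^{-1/4}$ to the average.

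By the Arzelà–Ascoli theorem, $\{N\le T\}$ contains a $\delta$-net $g_1,\dots,g_k$ for $\|\cdot\|$, with $k$ bounded in terms of $T$ and $\delta$ only. On this set Lemma 5 gives
$$|(\nu^g-\bar\nu)(f_{\sigma_j})|\le C\sqrt{\delta T}+\sum_{i\le k}|(\nu^{g_i}-\bar\nu)(f_{\sigma_j})|.$$
By the Bessel and Cauchy–Schwarz inequalities, the whole average is at most
$$C\big(T^{-1/4}+\sqrt{\delta T}+kT^{3/4}J^{-1/2}\big).$$
Choose $T$ large, then $\delta$ small, then $J$ large. ∎

### 5.3 Loss of memory

Fix a Banach limit $\operatorname{LIM}$ in the variable $\log(1/\varepsilon)$. This is a linear functional on bounded functions of $\varepsilon$. It lies between the lower and upper limits as $\varepsilon\to0$, and is invariant under $\varepsilon\mapsto\rho\varepsilon$ for each $\rho>0$. It serves only as a bookkeeping device, since the quantities in Theorem A are true limits by Lemma 4.

**Proposition 7.** There is $\kappa\in(0,\infty)$ such that $\bar\mu(f_r)\to\kappa I(f)$ as $r\to0$, for every $f\in C_c(\mathbb R^d\setminus0)$.

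Moreover, fix $n\ge0$ and a bounded equicontinuous family $\mathcal F$ of functions supported in a fixed compact subset of $\mathbb R^d\setminus0$. Then, uniformly in $\mathbf r=(r_1,\dots,r_n)$,
$$\operatorname{LIM}\ v(\mathbf r)^\alpha\varepsilon^{-d}\sum_{Y\in\mathcal C(\mathbf r)}Z_Y\sup_{f\in\mathcal F}|\mu_Y(f_r)-\kappa I(f)|\longrightarrow0\tag{5.1}$$
as $r/\min(1,r_n)\to0$.

*Proof.* **Step 1: conditioning.** Let $\rho\le\min(1,r_n/3)$, and consider $Q_{\mathbf r}$ on the lattice $\rho\varepsilon\mathbb Z^d$. Define
$$g(q)=\rho^{-\alpha}(W-\psi_{\rho U})(\rho q),\qquad q\in\bar B_1.$$
The function $g$, the conditions at $Y\setminus0$, and the constraints outside $B_\rho$ depend only on $\ell$ and the noise outside $\rho U$. Integrating first over the noise in $\rho U$ gives
$$Z_Y\,\mu_Y(f_\rho)=Z_Y[\nu^g(f)]\qquad\text{for }f\in C_c(B_1\setminus0),\tag{5.2}$$
where $\nu^g$ refers to the lattice $\varepsilon\mathbb Z^d$.

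We claim that
$$Q_{\mathbf r}[N(g)]\le C_n.\tag{5.3}$$
By (5.2) and (4.3), the $Q_{\mathbf r}$-integral of $\sum|z|^2\nu^g(z)$ is at most $C\sum_{j\ge0}2^{-j(2-\alpha)}$.

To bound $\|g\|_+$, let $\psi'$ be the field built from the dilated noise. For some affine $\ell'$,
$$\rho^{-\alpha}W(\rho q)=\tfrac12\rho^{2-\alpha}|q|^2+\psi'(q)-\ell'(q).$$
The left side vanishes at $0$ and is nonnegative at lattice points $\pm se_i$ with $s\in[1/2,1]$. So the coefficients of $\ell'$ are bounded by $C(1+\sup_{B_1}|\psi'|)$. Since $g=\frac12\rho^{2-\alpha}|q|^2+\psi'_{U^c}-\ell'$, Lemma 1 and Proposition 3 complete the proof of (5.3).

**Step 2: uniform decay.** For a test function $f=Ra$, define
$$\omega(\sigma)=\sup_{\mathbf r,\ \rho\le\min(1,r_n/3)}\ \operatorname{LIM}\ v(\mathbf r)^\alpha\varepsilon^{-d}\sum_{Y\in\mathcal C(\mathbf r)}Z_Y\,|\mu_Y(f_{\rho\sigma})-\bar\mu(f_\sigma)|.$$
We claim that $\omega(\sigma)\to0$ as $\sigma\to0$. Otherwise there are $\eta>0$, $\sigma_j\to0$ and pairs $(\mathbf r^j,\rho_j)$ for which the Banach limit exceeds $2\eta$. Passing to a subsequence, we may assume that the $a^{\sigma_j}$ have disjoint supports contained in $U$.

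Let $\pi_j$ be the image under $g$ of $Q_{\mathbf r^j}$ on the lattice $\rho_j\varepsilon\mathbb Z^d$. Let $\pi_0$ be the corresponding measure for a single contact and $\rho=1$. By (5.2), $\bar\nu(f_{\sigma_j})=\mu^\varepsilon(f_{\sigma_j})$, and this tends to $\bar\mu(f_{\sigma_j})$.

By (5.3), Lemma 6 applies with one $J$ for all $\varepsilon$. Apply $\operatorname{LIM}$ to its conclusion. By (5.2), the triangle inequality and the dilation invariance of $\operatorname{LIM}$, each of the $J$ terms has Banach limit greater than $2\eta$. This is a contradiction.

**Step 3: the constant.** For $n=0$, Step 2 says that
$$\sup_{\rho\le1}|\bar\mu(f_{\rho\sigma})-\bar\mu(f_\sigma)|\to0.$$
So $\lim_{\sigma\to0}\bar\mu(f_\sigma)$ exists for test functions. By Proposition 2(a) and density, it exists for all $f\in C_c(\mathbb R^d\setminus0)$.

The limit is a Radon measure invariant under $O(d)$ and under $f\mapsto f_r$. It therefore equals $\kappa I$ for some finite $\kappa\ge0$. Proposition 2(c) gives $\kappa>0$.

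Step 2 with $\rho=\min(1,r_n/3)$ now proves (5.1) for finite families of test functions. Every $\mathcal F$ as in the statement can be approximated uniformly by such families, with supports in a fixed compact subset of $\mathbb R^d\setminus0$. The approximation error is controlled by (4.3). ∎

## 6. Proof of Theorem A

Write $\langle\cdot\rangle_n=\operatorname{LIM}\langle\cdot\rangle_n^\varepsilon$ and $L=\log(1/m)$. For $|Y|=n+1$ put
$$u(Y)=\big(L^{-1}\log(1/s_k(Y))\big)_{k\le n}.$$

We remove one member of the closest pair at a time. Suppose that $\varphi$ vanishes unless $s_n<s_{n-1}/6$. By (4.1), each contributing set has a unique closest pair, so exactly two of its translates have $0$ in that pair. Thus
$$\langle\varphi\rangle^\varepsilon_n=\frac{\varepsilon^{-d}}2\sum_{Y\ni0,\ |Y|=n}Z_Y\sum_{0<|z|<s_{n-1}(Y)/3}\mu_Y(z)\,\varphi(Y\cup z).\tag{6.1}$$
Also $D(Y\cup z)=D(Y)\,|\Pi_Yz|$, where $\Pi_Y$ is the orthogonal projection onto $(\operatorname{span}Y)^\perp$. Sets with $D(Y)=0$ contribute nothing below. For the other sets, $\Pi_Y$ has rank $d-n+1$.

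### Step 1: no constraint on the volume

Let
$$\Omega_n=\{0<u_1<\dots<u_n\},\qquad A_n=n!\prod_{k=1}^n\frac{\kappa\beta_{d-k+1}}2.$$
We claim that for $n\le d-1$ and $G\in C_c(\Omega_n)$,
$$L^{-n}\langle D^\alpha G(u)\rangle_n\longrightarrow A_n\int G\qquad(m\to0).\tag{6.2}$$
For $n=0$ this is (2.3), with $\Omega_0$ a point of measure $1$.

For $n\ge1$, formula (6.1) applies when $m$ is small. Insert a partition of unity $\sum_r\vartheta(|z|/r)=1$, where $r$ runs over the powers of $2$ and $0\le\vartheta\in C_c(0,\infty)$. The sum splits into $O(L^n)$ blocks, indexed by $r$ and the class $\mathbf r$ of $Y$. Uniformly over these blocks,
$$D(Y)\le Cv(\mathbf r),\qquad r\le m^c\min(1,r_{n-1}),$$
$$G(u(Y\cup z))=G\big(u(Y),L^{-1}\log(1/r)\big)+o(1).$$

By (4.3), the last replacement costs $o(1)$ per block. The remaining sum over $z$ is $\mu_Y(f_r)$, with $f(z)=|\Pi_Yz|^\alpha\vartheta(|z|)$. By Proposition 7 we may replace it by $\kappa I(f)=\kappa\beta_{d-n+1}\log2$, again at cost $o(1)$ per block.

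The sum over $r$ is now a Riemann sum. With $\bar G=\int G\,du_n$, we obtain
$$\langle D^\alpha G(u)\rangle_n=\frac{n\kappa\beta_{d-n+1}}2\,L\,\langle D^\alpha\bar G(u)\rangle_{n-1}+o(L^n).$$
This proves (6.2) by induction.

### Step 2: prescribed volume

Fix $0\le\chi\in C_c(0,\infty)$ and put $\Sigma=\langle D^\alpha\chi(D/m)\rangle_d$. Let
$$\Omega=\{0<u_1<\dots<u_{d-1}<1-u_1-\dots-u_{d-1}\}.$$
Its volume is $|\Omega|=1/(d!\,(d-1)!)$; for $d=1$ it is a point of measure $1$. We claim that
$$L^{1-d}\,\Sigma\longrightarrow A_d\,|\Omega|\int\chi(s)\,\frac{ds}s.\tag{6.3}$$

Take $G\in C_c(\Omega)$ with $0\le G\le1$. For $T\ge2$, take a continuous $\vartheta_T$ with $1_{[0,T]}\le\vartheta_T\le1_{[0,2T]}$. Let $\Sigma'$ be the Banach limit of the right side of (6.1) with $n=d$ and $\varphi=D^\alpha\chi(D/m)$, after inserting the factor
$$G(u(Y))\,\vartheta_T(|z|/r),\qquad\text{where }r=m/v(\mathbf r)\text{ for }Y\in\mathcal C(\mathbf r).$$
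On the support of this factor, $r\le m^c\min(1,r_{d-1})$. So for small $m$, $\Sigma'$ is obtained from $\Sigma$ by giving each configuration a weight in $[0,1]$.

*The difference $\Sigma-\Sigma'$.* Consider a class of $(d+1)$-point sets whose scales have product $v$. It contributes to $\Sigma$ only if $v\ge cm$. By (4.2), its contribution is at most $C(m/v)^\alpha\min(1,1/r_1)$. By (4.5), the classes with $v>Tm/2$ contribute $O(T^{-\alpha}L^{d-1})$ in total.

In the other classes $\vartheta_T=1$, and $v$ takes a bounded number of values. Fix one such value. Classes with $r_1>1$ occur only if $d\ge2$. For each $r_1>1$ there are $O((L+\log r_1)^{d-2})$ of them, so together they contribute $o(L^{d-1})$.

The classes with $r_1\le1$ are indexed by points $u$ of a grid of mesh $(\log2)/L$ lying within $O(1/L)$ of $\Omega$. In such a class the weight is $G(u)+o(1)$. Summing over $v$ gives
$$0\le\Sigma-\Sigma'\le C\Big(T^{-\alpha}+\int_\Omega(1-G)+o(1)\Big)L^{d-1},\tag{6.4}$$
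with $C$ independent of $T$ and $G$.

*Evaluation of $\Sigma'$.* Put $\theta=D(Y)/v(\mathbf r)\in(0,2^{d-1}]$. Apart from the factor $G(u(Y))$, the inner sum equals $D(Y)^\alpha\mu_Y(f_r)$, where
$$f(z)=|\Pi_Yz|^\alpha\,\chi(\theta|\Pi_Yz|)\,\vartheta_T(|z|).$$
These functions form a bounded equicontinuous family supported in $\{c\le|z|\le2T\}$. There are $O(L^{d-1})$ classes of $Y$. So Proposition 7 lets us replace $\mu_Y(f_r)$ by $\kappa I(f)$ at total cost $o(L^{d-1})$.

Polar coordinates and the bound $|\Pi_Yz|^\alpha\chi(\theta|\Pi_Yz|)\le C\theta^{-\alpha}$ give
$$I(f)=\beta_1\int\chi(s)\,\frac{ds}s+O(\theta^{-\alpha}T^{-\alpha}).$$
Since $D(Y)^\alpha\theta^{-\alpha}=v(\mathbf r)^\alpha$, the error contributes $O(T^{-\alpha})$ per class, by Proposition 3. Hence
$$\Sigma'=\frac{d\kappa\beta_1}2\,\langle D^\alpha G(u)\rangle_{d-1}\int\chi(s)\,\frac{ds}s+\big(O(T^{-\alpha})+o(1)\big)L^{d-1}.$$
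Apply (6.2) and (6.4). Letting $m\to0$, then $T\to\infty$, and finally $G\uparrow1_\Omega$ proves (6.3).

### Step 3: conclusion

Let $0\le\gamma\in C_c(0,\infty)$. Put $m'=d!\,m$ and $\chi(s)=s^{2-\alpha}\gamma(s)$. By Lemma 4, (4.4) and (6.3),
$$\mathbb E\,\gamma(M/m)=\frac{(m')^{2-\alpha}}{d!}\,\langle D^\alpha\chi(D/m')\rangle_d=\Big(A\int\gamma(s)s^{-H}\,ds+o(1)\Big)m^{1-H}L^{d-1},$$
with $A$ as in (1.3). Approximating indicators gives, for each $0<\eta<1$,
$$\frac{\mathbb P(\eta m<M\le m)}{m^{1-H}L^{d-1}}\longrightarrow A\int_\eta^1s^{-H}\,ds.$$
By (4.6), the upper limit of $\mathbb P(M\le\eta m)/(m^{1-H}L^{d-1})$ is at most $C\eta^{1-H}$. Letting $\eta\to0$ proves the stated asymptotics. The formula for $\mathsf n((m,\infty))$ follows by integration by parts. ∎

## 7. Proof of Theorem B

**Upper bound on the probability.** Take the mesh $\varepsilon=r$; we may assume that $r$ is small. Suppose that $q\in S\cap\bar B_r$, with supporting affine function $\ell$ of slope $p$, and that $k-1\le\operatorname{osc}_r<k$ for an integer $k\ge1$. Since $\Phi-\ell$ is nonnegative and vanishes at $q$,
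$$(\Phi-\ell)(0)\le\Phi(0)+\Phi(2q)-2\Phi(q)\le5kr^\alpha.$$
Hence
$$\Phi(z)-\Phi(0)-p\cdot z\ge-5kr^H|z|\qquad(z\in r\mathbb Z^d).$$

Let $V_0^{(k)}$ be the volume $V_0$ computed with $h=|q|^2/2+6kr^H|q|$. The corresponding set of slopes contains the ball of radius $kr^H$ about $p$. So $V_0^{(k)}\ge cr^{dH}$. By Proposition 2(b), Proposition 2(d) and Lemma 1,
$$\mathbb P(S\cap\bar B_r\ne\emptyset)\le Cr^{-dH}\sum_{k\ge1}\mathbb E\big[V_0^{(k)};\ \operatorname{osc}_r\ge k-1\big]\le Cr^{d-dH}\sum_{k\ge1}e^{Ck-ck^2}.$$
The last series converges.

**Lower bound on the probability.** Let $\varepsilon\le r/2$ and $V=\sum_{y\in\Lambda\cap B_r}V_y$. By (2.3), $\mathbb EV\ge cr^d$.

Suppose $y=q_\varepsilon(p)\in B_r$. Compare $y$ with the lattice points $y\pm se_i$, where $s\in[r/2,r]$. This shows that $p$ lies within $C(1+\operatorname{osc}_r)r^H$ of the slope of a best affine approximation to $\psi$ on $B_{2r}$. Therefore $V\le C(1+\operatorname{osc}_r)^dr^{dH}$.

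By translation invariance, each measure $\varepsilon^{-d}V_y\,\mathbb P$ is $C$-tame. Lemma 1 then gives
$$\mathbb EV^2\le Cr^{dH}\sum_{y\in\Lambda\cap B_r}\mathbb E\big[V_y(1+\operatorname{osc}_r)^d\big]\le Cr^{d+dH}.$$
By the Cauchy–Schwarz inequality, $\mathbb P(V>0)\ge cr^{d(1-H)}$.

So, with at least this probability, $V>0$ for infinitely many $\varepsilon$ in a fixed sequence tending to $0$. The corresponding slopes are bounded, so a limit point of the minimizers lies in $S\cap\bar B_r$.

**Dimension.** Cover a bounded set by $O(r^{-d})$ balls of radius $r$. By stationarity and the upper bound, the expected number of them that meet $S$ is $O(r^{-dH})$. By Fatou's lemma, $S$ almost surely has locally finite $dH$-dimensional Hausdorff measure.

For the reverse inequality we use Handa's argument [6]. Every $q\in\Gamma(x)$ satisfies $\nabla\Phi(q)=x$, so $\nabla\Phi(S)=\mathbb R^d$. Since $\nabla\Phi$ is locally $\gamma$-Hölder for every $\gamma<H$, we have $d\le\dim S/\gamma$. Hence $\dim S=dH$. ∎
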